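\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\PV}{P.V.\!}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The nonlocal mean curvature flow of entire graphs]{Global existence, smoothness and nonuniqueness for the nonlocal mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
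\thanks{Keywords: Nonlocal mean curvature flow; Entire graphs; Interior gradient estimate; Weak Harnack inequality; Nonuniqueness.}

\begin{abstract}
We prove that every continuous entire graph, whatever its growth, is the initial value of a global classical solution of the fractional mean curvature flow, and that the evolving graphs are smooth at all positive times. The proof rests on interior estimates derived from a weak Harnack inequality for the linearized flow. The solution is unique if the initial function is uniformly continuous. This assumption cannot be dropped: in every dimension there is a bounded smooth initial function with uncountably many solutions.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about entire graphs that move by their fractional mean curvature. Throughout, $N\ge2$ and $\alpha\in(0,1)$. If a set $E\subset\R^N$ is of class $C^{1+\beta}$, $\beta>\alpha$, near $X\in\de E$, its fractional (nonlocal) mean curvature at $X$ is
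\[
H_E(X)=\PV\int_{\R^N}\big(\one_{E^c}(Y)-\one_E(Y)\big)K(X-Y)\,dY,\qquad K(Z):=|Z|^{-N-\alpha}.
\]
Open sets $E(t)$ form a nonlocal mean curvature flow if the outer normal velocity of $\de E(t)$ equals $-H_{E(t)}$. The flow goes back to Caffarelli and Souganidis \cite{CS}. Level set solutions were constructed in \cite{Imb,CMP}, and properties of smooth solutions were derived in \cite{SV}. Julin and La Manna \cite{JL} proved short time existence of classical solutions for bounded $C^{1,1}$ sets.

Put $n:=N-1$ and $\sigma:=1+\alpha$. For the subgraph $E_u=\{(x,z)\in\R^n\times\R:z<u(x)\}$, integration in the vertical variable gives
\begin{equation}\label{eq:H}
H(u)(x):=H_{E_u}(x,u(x))=-2\,\PV\int_{\R^n}G\Big(\frac{u(y)-u(x)}{|y-x|}\Big)\frac{dy}{|y-x|^{n+\alpha}},
\end{equation}
where $G(p)=\int_0^p(1+\theta^2)^{-\frac{N+\alpha}2}d\theta$. Since $G$ is bounded, no growth condition on $u$ is needed. The flow of subgraphs is described by
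\begin{equation}\label{eq:flow}
\de_tu+\sqrt{1+|\nabla u|^2}\,H(u)=0\quad\text{in }(0,\infty)\times\R^n,\qquad u(0)=u_0 .
\end{equation}
A \emph{classical solution} is a function $u\in C([0,\infty)\times\R^n)\cap C^1((0,\infty)\times\R^n)$ which satisfies \eqref{eq:flow} pointwise and is such that, for each $t>0$, $u(t)\in C^{1+\beta}_{loc}$ for some $\beta>\alpha$. We use the same term on other time intervals.

Attiogbe, Fall and Weth \cite{AFW} solved \eqref{eq:flow} for a short time when $\nabla u_0\in C^\gamma(\R^n)$ with $\gamma>\alpha$, and showed that $u(t)$ is smooth for $t>0$. Matioc and Walker \cite{MW} treated periodic data with any $\gamma>0$, and obtained global solutions for data close to a constant. Chen, Hu and Nguyen \cite{CHN} reached the scale invariant Lipschitz class under smallness conditions. Their solution is global if $\|\nabla u_0\|_{L^\infty}$ is small, and local if $\nabla u_0$ is uniformly close to one of its mollifications. For large data, Cesaroni and Novaga \cite{CN} studied the viscosity solution, which exists when $u_0$ is uniformly continuous. They state that it is $C^{1+\gamma}$ if $u_0$ is Lipschitz, and $C^\infty$ if in addition $H(u_0)$ is bounded; see, however, the comments on this last statement in \cite{AFW}. They leave open the smoothness for general Lipschitz data. Cameron \cite{Cam} proved that a set at finite distance from a Lipschitz subgraph becomes a Lipschitz subgraph after a waiting time.

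For the classical mean curvature flow, Ecker and Huisken \cite{EH1,EH2} proved that every locally Lipschitz entire graph has a global smooth evolution. Our first main result is the nonlocal counterpart of their theorem.

\begin{theorem}\label{th:exist}
For every $u_0\in C(\R^n)$, problem \eqref{eq:flow} has a classical solution $u$ on $[0,\infty)$ such that $D^ku$ and $\de_tD^ku$ exist and are continuous in $(0,\infty)\times\R^n$ for all $k\ge0$. It satisfies
\begin{equation}\label{eq:grad}
|\nabla u(t,x)|\le C\,\frac{R^{\sigma}}t\Big(1+\frac1R\osc_{B_{\Lambda R}(x)}u_0\Big)^{N+\alpha}\qquad\text{for }0<t\le R^{\sigma},
\end{equation}
and, for all $t>0$ and $k\ge0$,
\begin{equation}\label{eq:higher}
t^{\frac k\sigma}|D^{k+1}u(t,x)|+t^{\frac{k+\alpha}\sigma}|\de_tD^ku(t,x)|\le\Gamma_k\Big(t^{-\frac1\sigma}\osc_{B_{\Lambda t^{1/\sigma}}(x)}u_0\Big).
\end{equation}
The constants $C,\Lambda$ and the nondecreasing functions $\Gamma_k$ depend only on $N$ and $\alpha$.
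\end{theorem}

Here $D^k$ denotes derivatives in $x$. The exponent $N+\alpha$ in \eqref{eq:grad} is the one found by Cabr\'e and Cozzi \cite{CC} for stationary graphs. The next result concerns data that are uniformly controlled at infinity.

\begin{theorem}\label{th:unique}
Let $u$ be a solution as in Theorem \ref{th:exist}.
\begin{enumerate}
\item[(i)] If $\sup_x\osc_{B_1(x)}u_0<\infty$, then $u\in C^\infty((0,\infty)\times\R^n)$.
\item[(ii)] If $u_0$ is uniformly continuous, then every classical solution with initial value $u_0$, on any interval $[0,T]$, coincides with $u$.
\item[(iii)] If $u_0$ is Lipschitz with constant $L$, then $|\nabla u|\le L$ and
\[
\|\de_t^jD^ku(t)\|_{L^\infty}\le C(j,k,L,N,\alpha)\,t^{\frac{1-k}{\sigma}-j}\qquad\text{for }t>0,\ j+k\ge1 .
\]
\end{enumerate}
\end{theorem}

In particular, the solutions of \cite{AFW,MW,CHN} extend to all times. Part (iii) also gives $\|H(u(t))\|_{L^\infty}\le Ct^{-\alpha/(1+\alpha)}$, which was conjectured for flows out of Lipschitz cones in \cite[Section 4]{CN}. Without the assumption in (i), we make no claim about second or higher time derivatives.

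Daskalopoulos and S\'aez \cite{DS} proved that the curve shortening flow of a locally Lipschitz entire graph is unique, with no condition at infinity. One might therefore expect that uniform continuity is superfluous in (ii). Our last result shows that it is not, even for $N=2$.

\begin{theorem}\label{th:nonunique}
For all $N\ge2$ and $\alpha\in(0,1)$ there exists $u_0\in C^\infty(\R^n)$ with $|u_0|\le1$ for which \eqref{eq:flow} has a family of classical solutions $u_c$, $c\in[-\frac12,\frac12]$, no two of which agree on any time interval $[0,T]$. All of them are bounded by $1$ and belong to $C^\infty((0,\infty)\times\R^n)$.
\end{theorem}

In the fattening examples of \cite{CDNV}, nonuniqueness originates at a singular point. Here the graphs are smooth, and it comes from spatial infinity.

Let us describe the proofs. The linearization of \eqref{eq:flow} has a drift containing $H(u)$, on which we have no a priori bound. Moreover, the area bounds for minimizers used in \cite{CC} are not available. We show that the nonlocal second fundamental form controls the drift, with constants independent of the surface (Lemma \ref{lem:flux}). This allows us to use cutoff functions in the maximum principle, in the spirit of Korevaar \cite{Kor} and Ecker and Huisken \cite{EH2}. The outcome is a weak Harnack inequality which yields both \eqref{eq:grad} and a H\"older estimate for $\nabla u$. The idea of deducing a gradient bound from a weak Harnack inequality for the nonlocal Jacobi operator is that of \cite{CC}. For stationary graphs, Xu \cite{Xu} proved an estimate closely related to Lemma \ref{lem:flux}, also by comparing fluxes with the tangent half-space. Our treatment of the nonlocal term at a touching point, and of the tails in the H\"older estimate, follows Silvestre \cite{Sil}.

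Theorem \ref{th:nonunique} exploits an instability. A fine periodic array of vertical slabs of density $\frac12$ is stationary, but a small excess of $E$ far away makes it fill up very quickly. A chain of finer and finer arrays can then carry a prescribed height $c$ in from infinity in an arbitrarily short time.

Section \ref{s:prelim} contains notation and preliminary estimates. The weak Harnack inequality is proved in Section \ref{s:harnack}, and the interior estimates in Section \ref{s:interior}. Section \ref{s:lam} deals with periodic arrays of slabs. The main results are proved in Section \ref{s:main}.

\section{Notation and preliminary estimates}\label{s:prelim}

Balls in $\R^n$ and $\R^N$ are denoted by $B_r$ and $\cB_r$, respectively. The spaces $C^k_b$ and $C^\beta$ consist of bounded functions and carry their usual norms. Constants may always depend on $N$ and $\alpha$. We put
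\[
Q=Q(u)=\sqrt{1+|\nabla u|^2},\qquad \cH(u)=Q(u)H(u),\qquad E(t)=E_{u(t)} .
\]
The equation is invariant under translations, under $u\mapsto-u$, and under the scaling $u\mapsto r^{-1}u(r^\sigma t,rx)$. We often use that $H_E(X)\le H_F(X)$ if $F\subset E$ and $X\in\de E\cap\de F$.

Let $\delta^2v(x,y)=v(x+y)+v(x-y)-2v(x)$ and
\[
\cL_av(x)=\int_{\R^n}\delta^2v(x,y)\,a(x,y)\frac{dy}{|y|^{n+\sigma}} .
\]
Since $1<\sigma<2$, we have for $\beta\ge0$
\begin{equation}\label{eq:La}
\|\cL_av\|_{C^\beta}\le C\sup_y\|a(\cdot,y)\|_{C^\beta}\|\nabla v\|_{C^{1+\beta}} .
\end{equation}
Symmetrizing \eqref{eq:H} gives $\cH(u)=-\cL_{a_u}u$, where
\[
a_u(x,y)=Q(u)(x)\int_0^1G'\Big(\theta\frac{u(x+y)-u(x)}{|y|}+(1-\theta)\frac{u(x)-u(x-y)}{|y|}\Big)d\theta .
\]
The difference quotients here are averages of translates of derivatives of $u$. Hence a bound on $\|\nabla u\|_{C^\beta}$ gives a positive lower bound on $a_u$ and an upper bound on $\sup_y\|a_u(\cdot,y)\|_{C^\beta}$. For the same reason $\cH(u)\in C_b^k$ depends smoothly on $\nabla u\in C_b^{k+1}$, with derivatives bounded on bounded sets.

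We call a classical solution \emph{regular} on a compact interval $I$ if $\sup_{t\in I}\|\nabla u(t)\|_{C^k_b}<\infty$ for every $k$. By the last observation and induction, a regular solution is smooth in $I\times\R^n$, and all $\de_t^jD^ku$ with $j+k\ge1$ are bounded in terms of these norms. The only result on the flow that we quote is the following consequence of \cite[Theorems 1.1--1.3]{AFW}.

\begin{theorem}[\cite{AFW}]\label{th:AFW}
For every $M>0$ there is $T(M)>0$ with the following property. If $\|\nabla u_0\|_{C^2_b}\le M$, then \eqref{eq:flow} has a classical solution on $[0,T(M)]$ which is regular on $[\e,T(M)]$ for every $\e>0$ and satisfies $|\nabla u|\le\|\nabla u_0\|_{L^\infty}$.
\end{theorem}

\subsection{Two comparison principles}

\begin{lemma}\label{lem:ball}
There is $\kappa>0$ such that, for every classical solution and $0\le s<t$, all points of $E(t)\triangle E(s)$ lie within distance $\kappa(t-s)^{1/\sigma}$ of $\de E(s)$. In particular,
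\begin{equation}\label{eq:height}
\inf_{B_r(x)}u(s)-r\le u(t,x)\le\sup_{B_r(x)}u(s)+r\qquad\text{if }r>\kappa(t-s)^{1/\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
A ball of radius $r$ has curvature $hr^{-\alpha}$ for some constant $h>0$. Put $\kappa^\sigma=2\sigma h$. Suppose that $\overline{\cB_r(X)}\subset E(s)$ with $r>\kappa(t-s)^{1/\sigma}$, and let $r(\tau)=(r^\sigma-\kappa^\sigma(\tau-s))^{1/\sigma}$, so that $r'(\tau)=-2hr(\tau)^{-\alpha}$. At a first contact of $\de E(\tau)$ with $\overline{\cB_{r(\tau)}(X)}$, the inward velocity of $\de E(\tau)$ would be at least $2hr(\tau)^{-\alpha}$, while $H\le hr(\tau)^{-\alpha}$. So there is no contact, and $X\in E(t)$. The same argument applies to the complement.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u,v$ be classical solutions on $[t_0,t_1]$ such that $u$ is regular and $v-u$ is bounded. Then, for $t\in[t_0,t_1]$,
\[
\inf(v-u)(t_0)\le(v-u)(t)\le\sup(v-u)(t_0).
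\]
\end{lemma}

\begin{proof}
Let $\psi(x)=\sqrt{1+|x|^2}$. There is $C>0$ with $|\cH(u+\e\psi)-\cH(u)|\le C\e$ for $\e\in(0,1)$. The function $v-u-\e\psi-2C\e(t-t_0)$ attains its maximum. If this happens at a time $t>t_0$, then at that point $\nabla v=\nabla(u+\e\psi)$ and $H(v)\ge H(u+\e\psi)$. Thus $\de_t(v-u)\le C\e$ there, which contradicts maximality. Letting $\e\to0$ gives the upper bound. The lower bound follows by symmetry.
\end{proof}

\subsection{A Schauder estimate}

We need an estimate that requires no regularity of the coefficients in time. Results of this kind are known \cite{MP}. We include a short proof, based on the frequency localized maximum principle of \cite{WZ}.

\begin{lemma}\label{lem:schauder}
Let $\beta>0$ be a non-integer and $0<s<\beta+\sigma$. Let $a=a(t,x,y)$ satisfy $a\ge M^{-1}$ and $\|a(t,\cdot,y)\|_{C^\beta}\le M$. If $v\in C_c^\infty([0,T]\times\R^n)$ and $v(0)=0$, then
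\[
\sup_t\|v\|_{C^s}\le C(\beta,s,M)\sup_t\big(\|\de_tv-\cL_av\|_{C^\beta}+\|v\|_{C^{1+\beta}}\big).
\]
\end{lemma}

\begin{proof}
Put $f=\de_tv-\cL_av$. All norms below include the supremum in $t$. Let first $\beta<1$. We may assume $s>\sigma$, and we fix $s'\in(\sigma,\min\{s,2\})$. For $j\ge0$ let $v_j=\phi_j*v$ be the Littlewood--Paley piece of $v$ with spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. Then
\[
(\de_t-\cL_a)v_j(x)=\phi_j*f(x)+\iint\phi_j(x-x')\big(a(x',y)-a(x,y)\big)\frac{\delta^2v(x',y)}{|y|^{n+\sigma}}\,dy\,dx',
\]
and the right-hand side is bounded by $C2^{-j\beta}(\|f\|_{C^\beta}+\|v\|_{C^{s'}})$.

Let $|v_j|$ attain its maximum at $(t_0,x_0)$, say with $v_j(t_0,x_0)>0$. Then $t_0>0$, and at this point $\de_tv_j\ge0$ and $\delta^2v_j\le0$. Take a Schwartz function $\varphi\ge0$ with integral $1$ and spectrum in $B_{1/4}$. The spectra of $v_j$ and $2^{jn}\varphi(2^j\cdot)$ are disjoint, and $\varphi(y)\le C|y|^{-n-\sigma}$. Hence, at time $t_0$,
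\[
2v_j(x_0)=-\int2^{jn}\varphi(2^jy)\,\delta^2v_j(x_0,y)\,dy\le C2^{-j\sigma}(\de_t-\cL_a)v_j(x_0).
\]
Thus $\|v_j\|_{L^\infty}\le C2^{-j(\beta+\sigma)}(\|f\|_{C^\beta}+\|v\|_{C^{s'}})$. We sum over $j$ and absorb $\|v\|_{C^{s'}}$ by interpolation between $C^s$ and $L^\infty$. This proves the claim for $\beta<1$.

If $k<\beta<k+1$, we apply this case to $D^kv$. The additional terms $\cL_{D^ia}D^{k-i}v$, $1\le i\le k$, are bounded in $C^{\beta-k}$ by $C\|v\|_{C^{1+\beta}}$, thanks to \eqref{eq:La}.
\end{proof}

\section{A weak Harnack inequality for the linearized flow}\label{s:harnack}

In this section $u$ is a regular solution. At a fixed time we write $E=E(t)$, $\Sigma=\de E$, $X=(x,u(x))$, $Y=(y,u(y))$ and $k(x,y)=K(X-Y)$. The outer normal is $\nu=(-\nabla u,1)/Q$ and the surface measure is $dS=Q\,dy$. The linearization of \eqref{eq:flow} is
\[
\cP w:=\de_tw+\frac{H(u)}Q\nabla u\cdot\nabla w-2Q\,\PV\int_{\R^n}\big(w(y)-w(x)\big)k(x,y)\,dy .
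\]
The principal value may be taken with either $|y-x|>\e$ or $|Y-X|>\e$, since the two regions differ from symmetric ones by sets that contribute $O(\e^{1-\alpha})$. Differentiating \eqref{eq:flow} gives
\begin{equation}\label{eq:Pui}
\cP(\de_iu)=0,\qquad i=1,\dots,n.
\end{equation}
It is essential that the constants in this section do not depend on $u$.

\begin{lemma}\label{lem:flux}
Suppose that $0\in\Sigma$. Let $e=\nu(0)$ and $\Pi=\{Y\in\R^N:Y\cdot e<0\}$. Then, for every $r>0$,
\[
\tfrac12|H_E(0)|\le\mathcal D:=\int_{E\triangle\Pi}K\,dY\le C\big(r^{-\alpha}+r\mathcal A_r\big),\qquad\mathcal A_r:=\int_{\Sigma\cap\cB_r}(1-e\cdot\nu)K\,dS .
\]
\end{lemma}

\begin{proof}
The first inequality holds because $H_E(0)=2\int(\one_\Pi-\one_E)K$. For the second we may take $r=1$, by scaling. Fix $\chi\in C_c^\infty(\cB_1)$ with $0\le\chi\le1$ and $\chi=1$ on $\cB_{1/2}$. The field $V=\chi KY$ is tangent to $\de\Pi$, and
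\[
\operatorname{div}V=-\alpha\chi K+K\,Y\cdot\nabla\chi\qquad\text{for }Y\neq0.
\]
The set $\de\cB_\e\cap(E\triangle\Pi)$ has area $O(\e^N)$, so the flux of $V$ through it tends to zero with $\e$. The divergence theorem on $E\setminus\Pi$ and on $\Pi\setminus E$ therefore gives
\[
\alpha\mathcal D\le C-\int_\Sigma\sgn(Y\cdot e)\,(Y\cdot\nu)\,\chi K\,dS .
\]
For $|Y|\le1$ we use $|\nu-e|^2=2(1-e\cdot\nu)$ to get
\[
-\sgn(Y\cdot e)\,Y\cdot\nu\le|Y||\nu-e|\le(1-e\cdot\nu)+\tfrac12|Y|^2\le\tfrac32(1-e\cdot\nu)+\tfrac12|Y|^2\,e\cdot\nu .
\]
Finally, by the divergence theorem again,
\[
\int_\Sigma\chi|Y|^2K\,e\cdot\nu\,dS=\int_E\de_e\big(\chi|Y|^2K\big)\,dY\le C\int_{\cB_1}|Y|^{1-N-\alpha}dY\le C .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cutoff}
If $\eta\in C_b^2(\R^n)$ is nonnegative, then $\cP(\eta Q)\le C\|\eta\|_{C^2_b}\,Q$.
\end{lemma}

\begin{proof}
We may assume that $|\eta|,|\nabla\eta|,|D^2\eta|\le1$ and that the point in question is $X=0$. We regard $\eta$ as a function on $\R^N$ that does not depend on the last variable. We keep the notation of Lemma \ref{lem:flux} and put $g=|\nabla\eta(0)|$. By \eqref{eq:Pui},
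\begin{align*}
\Big(\de_t+\frac HQ\nabla u\cdot\nabla\Big)Q(0)&=2\,\PV\int\nabla u(0)\cdot\big(\nabla u(y)-\nabla u(0)\big)k\,dy\\
&=2Q(0)\,\PV\int\big(Q(y)\,e\cdot\nu(Y)-Q(0)\big)k\,dy .
\end{align*}
With $F=(\eta-\eta(0))K$, it follows that
\begin{align*}
\frac{\cP(\eta Q)}Q&=\frac HQ\nabla u\cdot\nabla\eta+2\,\PV\int_\Sigma\big(\eta(0)\,e\cdot\nu-\eta\big)K\,dS\\
&\le2g\mathcal D-2\,\PV\int_\Sigma F\,e\cdot\nu\,dS-2\int_\Sigma\eta\,(1-e\cdot\nu)K\,dS .
\end{align*}
We apply the divergence theorem to the field $Fe$ on $E$ and on $\Pi$. As before, the difference of the fluxes through $\de\cB_\e$ tends to zero, and there is no flux at infinity. Thus
\[
\PV\int_\Sigma F\,e\cdot\nu\,dS=\PV\int_{\de\Pi}F\,dS+\int_{\R^N}(\one_E-\one_\Pi)\,\de_eF\,dY .
\]
The first term on the right is bounded by $C$. Since $|\nabla F|\le C(g+\min\{|Y|,1\})K$, the second is bounded by $Cg\mathcal D+C$. Hence
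\[
\frac{\cP(\eta Q)}Q\le C+Cg\mathcal D-2\int_\Sigma\eta\,(1-e\cdot\nu)K\,dS .
\]
If $g=0$ we are done. Otherwise let $r=\theta g$ with $0<\theta\le\frac18$. From $\eta\ge0$ and $|D^2\eta|\le1$ we get $\eta(0)\ge g^2/2$, and so $\eta\ge g^2/4$ in $\cB_r$. Lemma \ref{lem:flux} now gives
\[
\frac{\cP(\eta Q)}Q\le C+C\theta^{-\alpha}g^{1-\alpha}+\big(C\theta-\tfrac12\big)g^2\mathcal A_r .
\]
It remains to fix $\theta=\theta(N,\alpha)$ small and to recall that $g\le1$.
\end{proof}

We now fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Then $\cP(\eta Q)\le C_0Q$ for some $C_0=C_0(N,\alpha)\ge1$. Let $A:=B_3\setminus B_2$. The weak Harnack inequality takes the following form.

\begin{proposition}\label{prop:harnack}
Let $u$ be regular on $[t_0,t_1]$. Let $w\ge0$ be bounded and continuous in $[t_0,t_1]\times\R^n$, of class $C^1$ in $t$ and $C^2$ in $x$ for $x\in B_2$. Let $m\in C^1([t_0,t_1])$ be nondecreasing with $m(t_0)=0$. If
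\[
\cP w+2Q\int_Aw(t,y)k(x,y)\,dy\ge(m'+C_0m)Q\qquad\text{in }(t_0,t_1]\times B_2,
\]
then $w\ge mQ$ in $[t_0,t_1]\times B_1$.
\end{proposition}

\begin{proof}
It suffices to show that $v=w-m\eta Q+\e(1+t-t_0)$ is positive for every $\e>0$. If not, there is a first time $t>t_0$ at which $v$ vanishes, necessarily at a point $x\in\operatorname{supp}\eta$. There $\de_tv\le0$ and $\nabla v=0$. Moreover $v(t,\cdot)\ge0$ in $\R^n$ and $v\ge w$ on $A$. Hence $\cP v\le-2Q\int_Awk\,dy$ at $(t,x)$. But $\cP v\ge\cP w-(m'+C_0m)Q+\e$, which contradicts the hypothesis.
\end{proof}

\section{Interior regularity of the flow}\label{s:interior}

\subsection{The gradient estimate}

\begin{proposition}\label{prop:grad}
Let $u$ be regular on $[0,T]$ with $T\le1$, and let $\osc_{B_3}u(t)\le M$ for $t\in[0,T]$. Then $|\nabla u(T,0)|\le C(1+M)^{N+\alpha}/T$.
\end{proposition}

\begin{proof}
We have $k(x,y)\ge(5+M)^{-N-\alpha}$ for $x\in B_2$ and $y\in A$. So Proposition \ref{prop:harnack} applies with $w=1$ and $m(t)=2|A|(5+M)^{-N-\alpha}\,t/(1+C_0)$. It gives $Q(T,0)\le1/m(T)$.
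\end{proof}

\subsection{H\"older continuity of the gradient}

In the rest of this section we assume, for some $L\ge1$, that
\begin{equation}\label{eq:hyp}
u\text{ is regular on }[-1,0]\quad\text{and}\quad|\nabla u|\le L\ \text{ in }[-1,0]\times B_4 .
\end{equation}
Constants may depend on $L$, but not on the behavior of $u$ outside $B_4$.

\begin{proposition}\label{prop:holder}
There are $\gamma\in(0,1)$ and $C>0$ such that $|\nabla u(0,x)-\nabla u(0,0)|\le C|x|^\gamma$ for $x\in B_1$.
\end{proposition}

\begin{proof}
Let $v=\chi\,\de_iu$, where $\chi\in C_c^\infty(B_4)$, $0\le\chi\le1$ and $\chi=1$ on $B_2$. Then $|v|\le L$. For $x\in B_1$, \eqref{eq:Pui} and the divergence theorem give
\[
\cP v=2Q\int(1-\chi(y))\,\de_iu(y)\,k(x,y)\,dy=-2Q\int_{E(t)}\de_{y_i}\big[(1-\chi(y))K(X-Y)\big]dY .
\]
Hence $|\cP v|\le C$ in $[-1,0]\times B_1$. Put
\[
\bar Q=1+L,\qquad\tau=\frac1{2C_0\bar Q},\qquad c_1=2(5\bar Q)^{-N-\alpha},\qquad\e=\frac{c_1|A|}{16},
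\]
and $r_j=4^{-j}r_0$, where $r_0\le\frac13$ and $\gamma$ will be chosen small. It suffices to find nested intervals $[a_j,b_j]$ of length $2L\,4^{-\gamma j}$ that contain the values of $v$ on $[-\tau r_j^\sigma,0]\times B_{3r_j}$. We start with $[a_0,b_0]=[-L,L]$.

Suppose that the intervals have been found up to index $j$. We rescale the flow by $r_j$ and set $\tilde v(t,x)=(v(r_j^\sigma t,r_jx)-a_j)/(b_j-a_j)$. For $t\in[-\tau,0]$ we have $0\le\tilde v\le1$ and $|\cP\tilde v|\le Cr_0^\sigma$ in $B_3$. By the earlier steps, $\dist(\tilde v(t,y),[0,1])\le(2|y|)^\gamma-1$ for $|y|\ge3$. Since $k(x,y)\le|x-y|^{-n-\sigma}$, both $w=\tilde v_+$ and $w=(1-\tilde v)_+$ satisfy in $[-\tau,0]\times B_2$
\[
\cP w\ge-Cr_0^\sigma-C\int_{|y|\ge3}\frac{(2|y|)^\gamma-1}{|y|^{n+\sigma}}\,dy\ge-\e,
\]
if $r_0$ and $\gamma$ are small. For one of these two functions, $\int_{-\tau}^{-\tau/2}\int_Aw\ge\tau|A|/4$. With this choice let
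\[
m(t)=c_1\int_{-\tau}^t\int_Aw\,dy\,ds,\qquad\bar w=w+\int_{-\tau}^t\big(\e+C_0\bar Qm(s)\big)ds .
\]
As $2k\ge c_1$ on $B_2\times A$, Proposition \ref{prop:harnack} applies to $\bar w$ and $m$. It gives $\bar w\ge m$ in $B_1$. Therefore
\[
w\ge\frac m2-\e\tau\ge\e\tau\qquad\text{in }[-\tau/2,0]\times B_1 .
\]
If also $4^{-\gamma}\ge1-\e\tau$, this provides the interval $[a_{j+1},b_{j+1}]$.
\end{proof}

\subsection{Higher derivatives}

\begin{proposition}\label{prop:higher}
For every $k\ge0$ we have $|D^{k+1}u(0,0)|+|\de_tD^ku(0,0)|\le C(k,L)$.
\end{proposition}

\begin{proof}
Let $(S_\beta)$ be the following statement: there are $r,C>0$, depending only on $\beta$ and $L$, such that $\|\nabla u(t)\|_{C^\beta(B_{4r})}\le C$ for $-r^\sigma\le t\le0$. Proposition \ref{prop:holder}, translated and rescaled, gives $(S_\gamma)$. We show that $(S_\beta)$, for a non-integer $\beta$, implies $(S_{\beta'})$ for all $\beta'<\beta+\alpha$.

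We may assume that $r$ is small and that $u(0,0)=0$. Then $|u|\le C$ in $[-r^\sigma,0]\times B_{4r}$ by \eqref{eq:height}. Let $\tilde u=\psi u$, where $\psi\in C_c^\infty(B_{4r})$ equals $1$ on $B_{3r}$, so that $\|\tilde u(t)\|_{C^{1+\beta}}\le C$. For $x\in B_{2r}$ we have $H(u)-H(\tilde u)=\Psi(t,x,u(t,x))$, where
\[
\Psi(t,X)=2\int\big(\one_{E_{\tilde u(t)}}-\one_{E_{u(t)}}\big)(Y)\,K(X-Y)\,dY .
\]
The integrand vanishes in $B_{3r}\times\R$, so all derivatives of $\Psi(t,\cdot)$ are uniformly bounded in $B_{2r}\times\R$. With $a=a_{\tilde u(t)}$ we obtain
\begin{equation}\label{eq:local}
\de_t\tilde u=\cL_a\tilde u+f\quad\text{in }[-r^\sigma,0]\times B_{2r},\qquad\|f(t)\|_{C^\beta(B_{2r})}\le C .
\end{equation}
Let $\zeta$ be a smooth cutoff supported in $(-r^\sigma,0]\times B_{2r}$ and equal to $1$ on $[-(r/4)^\sigma,0]\times B_r$. Then $v=\zeta\tilde u$ satisfies
\[
\de_tv-\cL_av=\zeta f+\tilde u\,(\de_t\zeta-\cL_a\zeta)-\sum_\pm\int\big(\zeta(x\pm y)-\zeta(x)\big)\big(\tilde u(x\pm y)-\tilde u(x)\big)\frac{a\,dy}{|y|^{n+\sigma}} .
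\]
The product of the two differences has $C^\beta$ norm at most $C\min\{|y|^2,1\}$. So the right-hand side is bounded in $C^\beta$, and Lemma \ref{lem:schauder} yields $(S_{\beta'})$.

By iteration $(S_\beta)$ holds for all $\beta$. The bound on $\de_tD^ku$ follows from \eqref{eq:local} and \eqref{eq:La}.
\end{proof}

\section{Instability of periodic arrays of slabs}\label{s:lam}

In this section $N=2$, points are written $X=(x,z)$, and $u$ is any classical solution. Let $\varrho$ be the $2$-periodic function with $\varrho(x)=|x|-\frac12$ for $|x|\le1$. For $|a|<\frac12$, the set $\{(x,z):\varrho(x)<a\}$ is an array of vertical slabs of density $\frac12+a$. For $D\subset\R^2$, let $D^r$ be its closed $r$-neighborhood. With the convention $\inf\emptyset=\infty$, put
\[
\Theta(t,D)=\inf\{\varrho(x):(x,z)\in D\setminus E(t)\}.
\]
Thus $\Theta(t,D)\ge a$ means that $E(t)$ contains $\{\varrho<a\}\cap D$, and $\Theta(t,D)>\frac12$ means that $D\subset E(t)$. By Lemma \ref{lem:ball},
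\begin{equation}\label{eq:erosion}
\Theta(t,D)\ge\Theta(0,D^\e)-\e\qquad\text{if }\kappa t^{1/\sigma}<\e .
\end{equation}
The influence of distant points is measured by
\[
b_r(t,X)=\int_{|Y-X|>r}\chi_t(Y)K(X-Y)\,dY,\qquad\chi_t:=\one_{E(t)}-\one_{E(t)^c}.
\]
We always have $|b_r|\le Cr^{-\alpha}$.

\begin{lemma}\label{lem:slab}
Let $r\ge2$, and let $\xi$ be smooth with $|\nabla\xi|,|D^2\xi|\le\mu\le\frac12$ in $\cB_r(X_0)$. Suppose that $\xi_0:=\xi(X_0)=\varrho(x_0)\in[-\frac14,\frac14]$, and let $F=\{\varrho<\xi\}$. Then
\[
\PV\int_{\cB_r(X_0)}(\one_F-\one_{F^c})K(X_0-Y)\,dY\ge J-C\mu r^{1-\alpha},
\]
where $J$ has the sign of $\xi_0$ and $C^{-1}|\xi_0|\le|J|\le C|\xi_0|$.
\end{lemma}

\begin{proof}
Let $J$ be the same integral for $F_0=\{\varrho<\xi_0\}$. Averaging with the reflection in the vertical line through $X_0$ gives
\[
J=\sgn(\xi_0)\int_{\cB_r\cap\{(y,\zeta):\,\dist(y,2\mathbb Z+1)<2|\xi_0|\}}K\,dY,
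\]
which has the stated properties. In $\cB_{1/4}(X_0)$ the function $\varrho$ is affine. There $F_0$ is a half-plane, and $F$ differs from a half-plane through $X_0$ only at points within distance $C\mu|Y-X_0|^2$ of its edge. So this ball contributes at most $C\mu$ to the difference of the two integrals. For $\frac14\le s\le r$, the set $(F\triangle F_0)\cap\cB_s(X_0)$ lies in $\{|\varrho-\xi_0|\le\mu s\}$, and hence has area at most $C\mu s^3$. Summation over dyadic annuli gives the error $C\mu r^{1-\alpha}$.
\end{proof}

\begin{proposition}\label{prop:barrier}
There are constants $0<\lambda_0<1<\lambda$ and $C_1$ such that the following holds with $f(a)=\min\{\lambda_0a,\lambda a\}$. Let $D\subset\R^2$, $r\ge2$, $b\in\R$ and $0<\e e^{\lambda T}\le\frac1{16}$. Let $a\in C^1([0,T])$ with $a\ge-\frac18$. Suppose that, for $t\in[0,T]$,
\begin{gather*}
\Theta(0,D^{2r})\ge a(0),\qquad\Theta(t,D^{2r})\ge a(t)-\e,\qquad b_r(t,\cdot)\ge b\ \text{ on }D^r,\\
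a'<f(a)+\min\{b/2,2b\}-C_1\e e^{\lambda T}r^{-\alpha}.
\end{gather*}
Then $\Theta(t,D)\ge a(t)$ for $t\in[0,T]$.
\end{proposition}

\begin{proof}
Fix $X_*\in D$. Let $\bar a=a-\delta$, where $\delta\in(0,\frac1{16})$ is so small that $\bar a$ still satisfies the differential inequality. Put
\[
\psi(t,X)=\e e^{\lambda t}|X-X_*|^2/r^2,\qquad\xi=\bar a-\psi .
\]
In $\cB_{2r}(X_*)$ we have $|\nabla\xi|,|D^2\xi|\le\mu:=4\e e^{\lambda T}/r\le\frac18$. It suffices to prove that $\varrho>\xi$ on $\overline{\cB_{2r}(X_*)}\setminus E(t)$ for all $t\in[0,T]$.

By hypothesis this holds for $t=0$, and for all $t$ at points with $|X-X_*|\ge r$. If it fails, there are a first time $t_0>0$ and a point $X_0\in\cB_r(X_*)\setminus E(t_0)$ such that
\[
\varrho-\xi\ge0\quad\text{on }\cB_{2r}(X_*)\setminus E(t)\ \text{ for }t\le t_0,
\]
with equality at $(t_0,X_0)$. We have $\xi_0:=\xi(t_0,X_0)=\varrho(x_0)\in[-\frac14,\frac12]$. So $x_0$ is not a minimum point of $\varrho$. Since $|\nabla\xi|<1$, the function $\varrho-\xi(t_0,\cdot)$ has no local minimum at $X_0$. Hence $X_0\in\de E(t_0)$.

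If $\xi_0\le\frac14$, let $\tilde\varrho=\varrho$. Otherwise let $h=\xi_0-\frac14$ and $\tilde\varrho=\varrho(\cdot\pm h)+h$, with the sign chosen so that $\varrho(x_0\pm h)=\frac14$. In both cases $\tilde\varrho\ge\varrho$, $\tilde\varrho(x_0)=\xi_0$, and $\tilde\varrho$ is affine near $x_0$. Hence $\nabla(\tilde\varrho-\xi)=q\nu$ at $(t_0,X_0)$ for some $q\in[\frac12,2]$. The function $t\mapsto(\tilde\varrho-\xi)(t,x_0,u(t,x_0))$ is nonnegative before $t_0$ and vanishes at $t_0$. This gives
\[
\de_t\xi(t_0,X_0)\ge-qH_{E(t_0)}(X_0).
\]
In $\cB_r(X_0)$, the set $E(t_0)$ contains $\{\tilde\varrho<\xi(t_0,\cdot)\}$. Lemma \ref{lem:slab} applies to a translate of this set, with $\min\{\xi_0,\frac14\}$ in place of $\xi_0$. If $\lambda_0$ is small and $\lambda$ is large, then $qJ\ge f(\xi_0)$. Since $f$ is $\lambda$-Lipschitz, we obtain at $(t_0,X_0)$
\[
\bar a'-\lambda\psi=\de_t\xi\ge f(\bar a)-\lambda\psi+\min\{b/2,2b\}-C\mu r^{1-\alpha}.
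\]
For $C_1=4C$ this contradicts the differential inequality.
\end{proof}

We deduce that density $\frac12$ persists for a bounded time, and that a small excess grows until the gaps close.

\begin{corollary}\label{cor:lam}
\begin{enumerate}
\item[(i)] For all $T,\e>0$ there are $r,\delta>0$ such that $\Theta(0,D^r)\ge-\delta$ implies $\Theta(t,D)\ge-\e$ for $t\in[0,T]$.
\item[(ii)] There is $C_2>0$ and, for each $a_0\in(0,\frac12]$, a time $\mathcal T(a_0)\le C_2(1+|\log a_0|)$ such that $\Theta(0,D^r)\ge a_0$ with $r=C_2a_0^{-1/\alpha}$ implies $D\subset E(\mathcal T(a_0))$.
\end{enumerate}
None of these constants depends on $D$ or $u$.
\end{corollary}

\begin{proof}
Fix $\tau\in(0,\frac1{64}]$ with $e^{\lambda\tau}\le2$ and $\kappa\tau^{1/\sigma}<\frac1{64}$. Suppose that $r\ge2$ and $\Theta(0,D^{3r})\ge a_0$. By \eqref{eq:erosion}, $\Theta(t,D^{2r})\ge a_0-\frac1{64}$ for $t\le\tau$. We use Proposition \ref{prop:barrier} with $T=\tau$, $\e=\frac1{32}$ and $b=-Cr^{-\alpha}$. It gives $\Theta(t,D)\ge a(t)$ on $[0,\tau]$ whenever
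\[
a(0)\le a_0,\qquad-\tfrac18\le a\le a_0+\tfrac1{64},\qquad a'<f(a)-C_3r^{-\alpha},
\]
where $C_3=C_3(\alpha)>0$.

If $a_0\le0$ and $|a_0|+C_3r^{-\alpha}\le\frac1{32}$, we take $a(t)=(a_0-C_3r^{-\alpha})e^{2\lambda t}$. Then $\Theta(t,D)\ge4(a_0-C_3r^{-\alpha})$ on $[0,\tau]$. Applying this $\lceil T/\tau\rceil$ times, with $r$ large, proves (i).

If $0<a_0\le\frac12$ and $C_3r^{-\alpha}\le\lambda_0a_0/4$, we take $a(t)=a_0(1+\lambda_0t/2)$. Then $\Theta(\tau,D)\ge qa_0$, where $q=1+\lambda_0\tau/2$. We repeat this with the radii $r_i=C(q^ia_0)^{-1/\alpha}$ until $q^ia_0>\frac12$. Since $\sum_i3r_i\le C_2a_0^{-1/\alpha}$, this proves (ii).
\end{proof}

\section{Proof of the main results}\label{s:main}

We call a classical solution \emph{admissible} if it is regular on every compact interval of positive times on which it is defined.

\begin{proof}[Proof of Theorem \ref{th:exist}]
\emph{Step 1: admissible solutions satisfy \eqref{eq:grad} and \eqref{eq:higher}.} For \eqref{eq:grad} we may take $R=1$. By \eqref{eq:height},
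\[
\osc_{B_3(x)}u(s)\le\osc_{B_{\kappa+4}(x)}u_0+2(\kappa+1)\qquad\text{for }s\le1 .
\]
Proposition \ref{prop:grad}, applied on $[t/2,t]$, gives \eqref{eq:grad} with $\Lambda=\kappa+4$. For \eqref{eq:higher} we may take $t=2$. Then \eqref{eq:grad} with $R=2$ bounds $\nabla u$ in $[1,2]\times B_4(x)$ in terms of the oscillation of $u_0$ on $B_{2\Lambda+4}(x)$. Proposition \ref{prop:higher} gives \eqref{eq:higher}, after enlarging $\Lambda$.

\emph{Step 2: data in $C_c^\infty$.} Let $u_0\in C_c^\infty(\R^n)$ and $L=\|\nabla u_0\|_{L^\infty}$. Theorem \ref{th:AFW} gives an admissible solution with $|\nabla u|\le L$ on some interval $[0,T_0]$. Suppose that we have such a solution on $[0,T]$, with $T\ge T_0$. By \eqref{eq:higher}, $\|\nabla u(t)\|_{C^2_b}\le M$ for $t\in[T_0/2,T]$, where $M$ depends only on $L$ and $T_0$. Let $\delta=\frac12\min\{T_0,T(M)\}$ and apply Theorem \ref{th:AFW} at time $T-\delta$. By \eqref{eq:height} and Lemma \ref{lem:comp}, the new solution agrees with $u$ on $[T-\delta,T]$. So it extends $u$ to $[0,T+\delta]$. Hence there is an admissible solution on $[0,\infty)$.

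\emph{Step 3: compactness.} Let $u^j$ be admissible solutions on $[0,\infty)$ with $u^j(0)\to u_0$ locally uniformly. By Step 2, such a sequence exists for every continuous $u_0$. By \eqref{eq:height} and Step 1, all $D^ku^j$ and $\de_tD^ku^j$ are locally bounded in $(0,\infty)\times\R^n$, uniformly in $j$. Along a subsequence, $D^ku^j\to D^ku$ locally uniformly in this set, for every $k$. Passing to the limit in \eqref{eq:height} with $s=0$ shows that $u$ is continuous up to $t=0$, with $u(0)=u_0$.

In \eqref{eq:H}, the region $|y-x|<\e$ contributes $O(\e^{1-\alpha})$, locally uniformly in $(t,x)$ and uniformly in $j$. On the remaining region dominated convergence applies, because $G$ is bounded. Hence $H(u^j)\to H(u)$, and $H(u)$ is continuous for $t>0$. It follows that $u$ is a classical solution. The spatial derivatives of the continuous function $\de_tu$ are locally bounded, so they are continuous by interpolation. The estimates pass to the limit, with $\Gamma_k(\cdot+1)$ in place of $\Gamma_k$.
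\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Under the assumption in (i), $\omega(r):=\sup_x\osc_{B_r(x)}u_0$ is finite for every $r$. By \eqref{eq:higher}, $u$ is admissible, and hence smooth for $t>0$.

If $u_0$ is uniformly continuous, then also $\omega(r)\to0$ as $r\to0$. By \eqref{eq:height}, every classical solution $v$ with $v(0)=u_0$ satisfies
\begin{equation}\label{eq:trace}
\|v(t)-u_0\|_{L^\infty}\le\omega(r)+r\qquad\text{if }r>\kappa t^{1/\sigma}.
\end{equation}
So $v-u$ is bounded on bounded time intervals, and $\|(v-u)(t_0)\|_{L^\infty}\to0$ as $t_0\to0$. Applying Lemma \ref{lem:comp} on $[t_0,T]$ and letting $t_0\to0$ gives (ii).

For (iii), the same argument applied to $u(t,x+h)$ and $u(t,x)$ gives $|\nabla u|\le L$. By scaling, it suffices to prove the remaining bounds for $t=1$. Estimate \eqref{eq:higher} bounds $\|\nabla u(s)\|_{C^k_b}$ for $s\in[\frac12,1]$ in terms of $k$ and $L$. These norms control all derivatives of a regular solution, as noted in Section \ref{s:prelim}.
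\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonunique}]
For a function of $x_1$ alone, the curvature in $\R^N$ is a fixed positive multiple of the curvature in $\R^2$. We may therefore assume that $N=2$.

\emph{Step 1: the initial function.} Let $x_0=0$ and, for $k\ge1$,
\begin{gather*}
x_k=x_{k-1}+\frac1k,\qquad\delta_k=2^{-2^k},\qquad e_k=\sum_{j\ge k}j^{-1-\alpha/2},\\
I_k=[x_{k-1},x_k],\qquad J_k=[x_{k-1}+\delta_k,\,x_k-\delta_k].
\end{gather*}
Then $x_k\to\infty$, $e_k\to0$ and $\delta_{k+1}=\delta_k^2$. Numbers $p_k\in(0,\delta_{k+1}^4)$ will be chosen successively. We put $u_0=0$ on $(-\infty,0]$ and
\[
u_0(x)=-\psi_k(x)\,g\Big(\frac{\varrho(x/p_k)}{p_k}\Big)\qquad\text{for }x\in I_k .
\]
Here $g$ is a fixed smooth, odd, nondecreasing function with $g=1$ on $[\frac12,\infty)$. The smooth cutoff $\psi_k$ takes values in $[0,1]$, vanishes near $\de I_k$, and equals $1$ at distance at least $p_k$ from $\de I_k$. Then $u_0\in C^\infty(\R)$ and $|u_0|\le1$.

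For $m\ge1$ and $|c|\le\frac12$, choose a smooth function with values in $[-1,1]$ which equals $u_0$ on $(-\infty,x_m]$ and equals $c$ on $[x_m+\delta_{m+1},\infty)$. Let $u^{m,c}$ be the solution with this initial value. It is admissible, and $|u^{m,c}|\le1$ by \eqref{eq:trace} and Lemma \ref{lem:comp}. We shall find $k_0$, the numbers $p_k$, and times $t_k\to0$ such that
\begin{equation}\label{eq:claim}
|u^{m,c}(t_k,x)-c|\le e_k\qquad\text{for all }x\in J_k,\ \ m\ge k\ge k_0,\ \ |c|\le\tfrac12 .
\end{equation}
This proves the theorem. Indeed, by Step 3 of the proof of Theorem \ref{th:exist}, a subsequence of $u^{m,c}$ converges as $m\to\infty$ to a solution $u_c$ with initial value $u_0$. It is smooth for $t>0$ by Theorem \ref{th:unique}(i), and it satisfies \eqref{eq:claim} for all $k\ge k_0$. So $u_c(t_k)\ne u_{c'}(t_k)$ as soon as $2e_k<|c-c'|$.

We only prove the lower bound in \eqref{eq:claim}. The upper bound follows by applying the same argument to $-u^{m,c}$, because $-\varrho=\varrho(\cdot+1)$.

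\emph{Step 2: the order of the choices.} The index $k_0$ will depend only on $\alpha$, and $p_k$ is arbitrary for $k<k_0$. Let $k\ge k_0$, and suppose that $p_1,\dots,p_{k-1}$ have been fixed. Write $p=p_k$ and
\[
s_k=p^5,\qquad\ell=\frac{\delta_k}4,\qquad T=5\Big(\frac{C_2}\ell\Big)^{\alpha},\qquad a_0=\frac{Tp^\alpha}5,\qquad t_k=s_k+p^\sigma\big(T+\mathcal T(a_0)\big).
\]
Since $t_k\to0$ as $p\to0$, we can require that $t_k\le s_{k-1}$. This ensures $t_j\le s_k$ for all $j>k$. Below, $o(1)$ denotes quantities that tend to zero with $p$, at a rate depending only on $\alpha$, $k$ and $p_1,\dots,p_{k-1}$. In particular, the smallness required of $p$ will not depend on $m$, $c$ or the later $p_j$.

Fix $m\ge k$ and $c$, and let $E(t)$ be the subgraph of $u^{m,c}(t)$. We argue by downward induction on $k$. Thus we assume that the lower bound in \eqref{eq:claim} holds for the indices $j$ with $k<j\le m$, and we show that $S:=J_k\times\{c-e_k\}$ is contained in $E(t_k)$.

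We mark with a tilde the quantities of Section \ref{s:lam} for the rescaled flow $\tilde E(t)=p^{-1}E(s_k+p^\sigma t)$. Let $Z$ be a fixed compact subset of $(x_{k-1},x_k)\times(-1,1)$. The form of $u_0$ and \eqref{eq:erosion} give the first of the following inequalities for small $p$, because $\kappa s_k^{1/\sigma}<p^2/2$. The second then follows from Corollary \ref{cor:lam}(i), applied with a slightly larger compact set:
\begin{equation}\label{eq:neutral}
\tilde\Theta(0,p^{-1}Z)\ge-p,\qquad\inf_{0\le t\le T}\tilde\Theta(t,p^{-1}Z)\ge-o(1).
\end{equation}

\emph{Step 3: the influence of distant points.} We claim that, for $k_0$ large and $p$ small,
\begin{equation}\label{eq:bias}
b_\ell(t,X)\ge1\qquad\text{for }X=(x,z)\in S^{2\ell},\quad s_k\le t\le s_k+p^\sigma T .
\end{equation}
Note that $x\in I_k$ and $\dist(x,\de I_k)\ge\delta_k/2$. For $k_0$ large, the square
\[
U=\{Y=(y,\zeta):|y-x|<\tfrac14,\ |\zeta-z|<\tfrac14\}
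\]
lies in $(0,\infty)\times[-\frac78,\frac78]$. The complement of $U$ contributes at least $-C$ to $b_\ell$. Here and in the rest of this step, $C$ depends only on $\alpha$. We divide $U\setminus\cB_\ell(X)$, where the kernel is at most $\ell^{-2-\alpha}$, into three parts.

(a) \emph{The part $y<x_{k-1}$.} By Lemma \ref{lem:ball}, $\chi_t=\chi_0$ there outside a set of area $o(1)$. For $|\zeta|<1$ and $j<k$, we have $\chi_0(y,\zeta)=-\sgn\varrho(y/p_j)$ for all $y\in I_j$ outside a set of length $Cp_j$. Hence $|\int_I\chi_0(y,\zeta)\,dy|\le Cp_j$ for every interval $I\subset I_j$. On $I_j$ the kernel is monotone in $y$, and $\dist(x,I_j)\ge\delta_{j+1}/2$. By the second mean value theorem, this part contributes at least
\[
-C\sum_{j<k}p_j\delta_{j+1}^{-2-\alpha}-o(1)\ge-C-o(1).
\]

(b) \emph{The part $y\in I_k$.} By \eqref{eq:neutral}, on each fixed compact set $Z$ we have $\chi_t(Y)\ge\sgn(-o(1)-\varrho(y/p))$ almost everywhere. The right-hand side converges weakly to zero as $p\to0$. The kernels, restricted to this part, form a relatively compact family in $L^1$ as $X$ varies. So the contribution is at least $-o(1)$.

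(c) \emph{The part $y>x_k$.} Let $h=c-e_{k+1}$. For each $j>k$, the set $J_j\times(-\infty,h)$ is contained in the flow at some time not later than $s_k$. This time is $t_j$ if $j\le m$, by the induction hypothesis, and $0$ if $j>m$. The number of $J_j$ within distance $\frac14$ of $I_k$ is finite. So Lemma \ref{lem:ball} gives $\chi_t(Y)\ge\sgn(h-\zeta)$ for $y\in\bigcup_{j>k}J_j$, outside a subset of $U$ of area $o(1)$. The remaining values of $y$ form a set of length at most $4\delta_k^2$, at distance at least $\delta_k/2$ from $x$. They cause a loss of at most $C\delta_k^2\delta_k^{-1-\alpha}\le C$. For $k_0$ large we have $\frac12k^{-1-\alpha/2}\le h-z<\frac14$. By the symmetry of the kernel about $\zeta=z$,
\begin{align*}
\int_{U\cap\{y>x_k\}}\sgn(h-\zeta)K(X-Y)\,dY&=\int_{U\cap\{y>x_k,\ |\zeta-z|<h-z\}}K(X-Y)\,dY\\
&\ge\frac1k\cdot k^{-1-\alpha/2}\Big(\frac3k\Big)^{-2-\alpha}.
\end{align*}
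In the last step we kept only the points with $y<x_k+\frac1k$ and $|\zeta-z|<\frac12k^{-1-\alpha/2}$.

Altogether, $b_\ell\ge3^{-2-\alpha}k^{\alpha/2}-C-o(1)$. This proves \eqref{eq:bias}.

\emph{Step 4: the gaps close.} We apply Proposition \ref{prop:barrier} to $\tilde E$ on $[0,T]$ with
\[
D=p^{-1}S^\ell,\qquad r=\ell/p,\qquad b=p^\alpha,\qquad a(t)=-p+p^\alpha t/4,
\]
and with $\e$ defined by $\e e^{\lambda T}=\min\{\frac1{16},\frac{\ell^\alpha}{8C_1}\}$. Note that $\e$ does not depend on $p$. For small $p$, the hypotheses on $\tilde\Theta$ follow from \eqref{eq:neutral}, since $3\ell<\delta_k$. The bound $\tilde b_r\ge p^\alpha$ on $D^r$ is \eqref{eq:bias} after rescaling. The differential inequality holds for small $p$ because its right-hand side is at least
\[
-\lambda p+\frac{p^\alpha}2-\frac{p^\alpha}8>\frac{p^\alpha}4 .
\]
We conclude that $\tilde\Theta(T,p^{-1}S^\ell)\ge a(T)\ge a_0$ for small $p$. By the choice of $T$ we have $C_2a_0^{-1/\alpha}=\ell/p$. Corollary \ref{cor:lam}(ii) therefore gives $p^{-1}S\subset\tilde E(T+\mathcal T(a_0))$, that is, $S\subset E(t_k)$. This completes the induction and proves \eqref{eq:claim}.
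\end{proof}

\end{document}
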